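\documentclass[12pt,oneside,leqno]{amsart}
\usepackage{amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PGSp}{PGSp}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\cay}{cay}
\def\A{{\mathbf A}}
\def\K{{\mathbf K}}
\def\g{{\mathfrak g}}
\def\n{{\mathfrak n}}
\def\p{{\mathfrak p}}
\def\OO{{\mathcal O}}

\begin{document}

\title[Dihedral Twists and Bessel Periods]{On the Simultaneous Non-Vanishing of Dihedral Twists and Bessel Periods}
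\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that any two globally generic cuspidal representations of $\SO_5$ over a number field have a common Bessel model, attached to a quadratic field whose completions can be prescribed at finitely many odd places. The proof applies the functional equation of a Rankin convolution to pass from degenerate Fourier coefficients to anisotropic ones. It follows that for any four cuspidal representations $\pi_1,\dots,\pi_4$ of $\PGL_2$, there are infinitely many dihedral cuspidal representations $\sigma$ for which the four central values $L(1/2,\pi_i\times\sigma)$ are all non-zero. No algebraicity is assumed, so the result covers Maass forms and arbitrary base fields.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $F$ be a number field with adele ring $\A$. Suppose $K/F$ is a quadratic field extension and $\chi$ is a character of $\A_K^\times/K^\times\A^\times$. Write $\sigma_\chi$ for the automorphic induction of $\chi$ to $\GL_2(\A)$, which is cuspidal when $\chi^2\neq1$. Given cuspidal representations $\pi_1,\dots,\pi_r$ of $\PGL_2(\A)$, the simultaneous non-vanishing problem for dihedral twists asks for a pair $(K,\chi)$ such that
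\begin{equation}\label{eqn-problem}
L(1/2,\pi_1\times\sigma_\chi)\cdots L(1/2,\pi_r\times\sigma_\chi)\neq0 .
\end{equation}
In this paper we solve the problem for $r\leq4$, by studying Fourier coefficients of cusp forms on the split group $G=\SO_5\simeq\PGSp_4$. We begin with what was known.

\subsection{Dihedral Twists of Four Cusp Forms}
By a theorem of Waldspurger \cite{Wal85}, a factor in \eqref{eqn-problem} is non-zero whenever $\pi_i$ has a non-zero $\chi$-period along $K^\times$. The case $r=1$ has been studied extensively, and Michel--Venkatesh \cite{MV07} give quantitative results for class group characters.

For $r=2$ one can use the theta lift of $\pi_1\boxtimes\pi_2$ to $G$. Its Bessel periods factor through the toric periods of $\pi_1$ and $\pi_2$, as shown by Prasad--Takloo-Bighash \cite{PTB11}, so a single anisotropic Fourier coefficient of the lift gives \eqref{eqn-problem}. For certain pairs of holomorphic newforms, Saha--Schmidt \cite{SS13} refine this method to produce class group characters of many imaginary quadratic fields.

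For larger $r$, there are results of two other kinds. Nordentoft \cite{Nor24} treats many forms at once, but twists them by different characters $\chi_1,\dots,\chi_r$ with trivial product. The theorems of Cornut--Vatsal \cite{CV07} and Hsieh \cite{Hsi14} give non-vanishing for most characters in suitable anticyclotomic towers. Statements of that kind can be applied to several forms together, but they require holomorphic forms and a CM field $K$. To our knowledge, \eqref{eqn-problem} was open for three Maass forms on $\mathrm{SL}_2(\mathbf Z)$.

Call a finite place $v$ \emph{odd} if its residue characteristic $p$ is odd. We say that $\chi$ is \emph{wildly ramified} at $v$ if it is non-trivial on a pro-$p$ subgroup of $(K\otimes F_v)^\times/F_v^\times$. At an odd place this forces $\chi^2\neq1$.

\begin{theorem}\label{thm-four}
Let $\pi_1,\pi_2,\pi_3,\pi_4$ be cuspidal automorphic representations of $\PGL_2(\A)$. Let $S$ be a finite set of odd places, and for $v\in S$ let $K_v$ be a quadratic \'etale $F_v$-algebra. Then there are infinitely many quadratic fields $K/F$ admitting a character $\chi$ of $\A_K^\times/K^\times\A^\times$ such that
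\begin{enumerate}[(i)]
\item $K\otimes F_v\simeq K_v$ and $\chi$ is wildly ramified at $v$, for all $v\in S$,
\item $\sigma_\chi$ is cuspidal, and
\item $L(1/2,\pi_i\times\sigma_\chi)\neq0$ for $i=1,2,3,4$.
\end{enumerate}
\end{theorem}

\begin{remark}
We do not control $K$ or $\chi$ outside $S$. In particular, $\chi$ may be ramified elsewhere and need not have finite order, so Theorem~\ref{thm-four} does not contain the statement of \cite{SS13} on class group characters. Our method also does not reach $r\geq5$.
\end{remark}

\subsection{Common Bessel Models on $G$}
The Fourier coefficients $\varphi_T$ of a cusp form $\varphi$ on $G$, taken along the Siegel unipotent radical, are indexed by the vectors $T$ of a ternary quadratic space. When $(T,T)$ is not a square, $T$ determines a quadratic field $K$, and $\varphi_T$ decomposes under $K^\times/F^\times$ into \emph{Bessel periods} (Definition~\ref{defn-bessel}). Theorem~\ref{thm-four} is obtained by applying the next result to two theta lifts.

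\begin{theorem}\label{thm-bessel}
Let $\Pi_1$ and $\Pi_2$ be irreducible, globally generic, cuspidal automorphic representations of $G(\A)$, and let $S$ and $K_v$ be as in Theorem~\ref{thm-four}. Then for infinitely many quadratic fields $K/F$ there is a character $\chi$, satisfying condition \textup{(i)} of Theorem~\ref{thm-four}, such that $\Pi_1$ and $\Pi_2$ both have a $(K,\chi)$-Bessel model.
\end{theorem}

We prove Theorem~\ref{thm-bessel} by integrating $\varphi_1\overline{\varphi_2}$, with $\varphi_i\in\Pi_i$, against a Siegel Eisenstein series. For holomorphic forms this is the classical Rankin convolution; see \cite{Yam90}. The integral unfolds to a sum over orbits of vectors $T$, and the terms with $(T,T)$ a non-square detect common Bessel models. If $\Pi_1\neq\Pi_2$, these terms have no evident positivity. However, generic forms also have Fourier coefficients at isotropic $T$. These contribute an Euler product of Whittaker integrals, which can be made non-zero.

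Two steps carry this non-vanishing over to the terms of interest. First, we separate the isotropic term from all the others by a limiting argument at one auxiliary place. Second, at the places in $S$ we construct test vectors which see the isotropic term on one side of the functional equation, and only the prescribed algebra $K_v$ on the other side. They are built from two regular nilpotent elements whose difference is central in the Siegel Levi subalgebra (Lemma~\ref{lemma-pair}). The intertwining operator never has to be computed.

Our Whittaker functions are translates of the vectors of Howe and Rodier \cite{Rod75,Bar97}. The use of a highly ramified twist to make a local calculation independent of the representation goes back to the stability of $\varepsilon$-factors \cite{JS85}. Matching the Lie algebra parameters of three vectors in a trilinear form is in the spirit of the orbit method, as developed in \cite{NV21}.

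\subsection{The Structure of the Paper}
Section~\ref{sec-algebra} fixes notation and constructs the pair of nilpotent elements. Section~\ref{sec-rankin} defines the Rankin convolution and unfolds it. The isotropic term is isolated in Section~\ref{sec-isolate}. In Section~\ref{sec-test} we construct the test vectors and prove Theorem~\ref{thm-bessel}, and in Section~\ref{sec-application} we deduce Theorem~\ref{thm-four}.

\section{Algebraic Preliminaries}\label{sec-algebra}
\subsection{Standard Notation}
Fix a non-trivial character $\psi$ of $\A/F$. For an algebraic group $\mathcal G$ over $F$, put $[\mathcal G]=\mathcal G(F)\backslash\mathcal G(\A)$. Compact quotients are given volume $1$. When a finite place $v$ is fixed, $\OO$ denotes the ring of integers of $F_v$ and $\p$ its maximal ideal.

\subsection{The Group $G$}
Let $V$ have ordered basis $e_1,e_2,e_0,e_{-2},e_{-1}$ and symmetric bilinear form $(e_i,e_j)=\delta_{i,-j}$. Put $G=\SO(V)$, and let $V_0$ be the span of $e_2,e_0,e_{-2}$. We identify $\g=\Lie(G)$ with $\wedge^2V$ through
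$$(x\wedge y)z=(y,z)x-(x,z)y .$$
For endomorphisms $X,Y$ of $V$, set $\langle X,Y\rangle=-\frac12\tr(XY)$. Then
$$\langle x\wedge y,x'\wedge y'\rangle=(x,x')(y,y')-(x,y')(y,x').$$
In particular, at an odd place the pairing is perfect on $\g(\OO)$.

Fix a maximal compact subgroup $\K=\prod_v\K_v$ of $G(\A)$ in good position relative to the diagonal torus, with $\K_v=G(\OO)$ at the odd places.

\subsection{The Siegel Parabolic Subgroup $P$}
Let $P=MN$ be the stabilizer of the line $Fe_1$, with Levi factor $M=\GL_1\times\SO(V_0)$. Write $\nu(p)$ for the eigenvalue of $p\in P$ on $e_1$. The modulus character of $P$ is $\delta=|\nu|^3$. The group $N$ is abelian, with Lie algebra $\n=e_1\wedge V_0$, and we put $n(x)=\exp(e_1\wedge x)$ for $x\in V_0$. For $T\in V_0$ and $m\in M$, define
$$\psi_T(n(x))=\psi((T,x)),\qquad m*T=\nu(m)^{-1}mT .$$
Then $\psi_{m*T}(mnm^{-1})=\psi_T(n)$.

Let $H=e_1\wedge e_{-1}$. Its centralizer in $G$ is $M$. Every $Y\in\g$ decomposes uniquely as
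$$Y=a(Y)H+e_1\wedge x(Y)+e_{-1}\wedge y(Y)+R(Y),$$
with $a(Y)$ a scalar, $x(Y),y(Y)\in V_0$, and $R(Y)\in\wedge^2V_0$. Note that $\langle Y,e_1\wedge x\rangle=(y(Y),x)$. Conjugation by $n(x)$ fixes $y(Y)$ and subtracts $x\wedge y(Y)$ from $R(Y)$. So if $Y'=\Ad(nm)Y$, then
\begin{equation}\label{eqn-semi-invariants}
y(Y')=m*y(Y),\qquad y(Y')\wedge R(Y')=\nu(m)^{-1}\,y(Y)\wedge R(Y).
\end{equation}
Let $w\in G(F)$ interchange $e_1$ and $e_{-1}$ and act as $-1$ on $V_0$. We have
\begin{equation}\label{eqn-w}
\Ad(w)H=-H,\qquad y(\Ad(w)Y)=-x(Y),\qquad R(\Ad(w)Y)=R(Y).
\end{equation}
Since $\Ad(n(x))(-H)=-H+e_1\wedge x$, it follows that
\begin{equation}\label{eqn-Pw}
\{g\in G\colon \Ad(g)H+H\in\n\}=Pw .
\end{equation}

\subsection{The Borel Subgroup $B$}
Let $B$ be the upper triangular Borel subgroup, $\overline B$ its opposite, and $U$ the unipotent radical of $B$. Then $U=U_MN$, where $U_M$ consists of the elements $u(r)=\exp(r\,e_2\wedge e_0)$. The simple roots $\alpha_1$ and $\alpha_2$ correspond to $e_1\wedge e_{-2}$ and $e_2\wedge e_0$. They form a basis for the characters of the diagonal torus, on which $\nu=\alpha_1\alpha_2$. Put
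$$Y_0=e_{-1}\wedge e_2+e_{-2}\wedge e_0,\qquad \psi_U(u)=\psi(\langle Y_0,u-1\rangle)\quad(u\in U).$$
Thus $Y_0$ is regular nilpotent and $\psi_U(u(r)n(x))=\psi(r+(e_2,x))$. We will use the two cocharacters
$$d(t)=\diag(t,t,1,t^{-1},t^{-1}),\qquad \rho(t)=\diag(t^2,t,1,t^{-1},t^{-2}).$$
Under the action $*$, the non-zero isotropic vectors of $V_0$ form a single $M$-orbit over any extension field of $F$. The stabilizer of $e_2$ is $DU_M$, where $D$ is the image of $d$, and $d(t)u(r)d(t)^{-1}=u(tr)$.

\subsection{A Pair of Nilpotent Elements}
\begin{lemma}\label{lemma-pair}
Let $v$ be an odd place and $\Delta\in F_v^\times$. There are $u_1,u_2\in U(\OO)$ such that the elements $Y_i=\Ad(u_i)Y_0$ have the following properties.
\begin{enumerate}[(i)]
\item $Y_2-Y_1=cH$ for some non-zero $c\in\OO$.
\item If $g\in P(F_v)w$ and $Y=\Ad(g)Y_1$, then $(y(Y),y(Y))\in\Delta F_v^{\times2}$ and $y(Y)\wedge R(Y)\neq0$.
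\end{enumerate}
\end{lemma}
\begin{proof}
Multiplying $\Delta$ by a square, we may assume $\Delta\in\p$. Consider
$$X_a=Y_0+aH+e_1\wedge(\gamma e_2+ze_{-2})+\beta\,e_2\wedge e_0
=\begin{pmatrix}a&z&0&\gamma&0\\-1&0&\beta&0&-\gamma\\0&-1&0&-\beta&0\\0&0&1&0&-z\\0&0&0&1&-a\end{pmatrix}.$$
Its characteristic polynomial is
$$\lambda^5+(2z+2\beta-a^2)\lambda^3+(z^2+2\beta z-2a^2\beta-2\gamma)\lambda,$$
which is even in $a$. Take
$$z=-\Delta,\qquad \beta=\tfrac12-z,\qquad \gamma=-\tfrac12(1-3z+z^2).$$
Then $X_1$ and $X_{-1}$ are both nilpotent, and $X_{-1}-X_1=-2H$. With $x=x(X_1)$ and $R=R(X_1)$, we find
\begin{equation}\label{eqn-xx}
(x,x)=\Delta(1+3\Delta+\Delta^2)\in\Delta F_v^{\times2},\qquad x\wedge R=(\gamma-z\beta)\,e_2\wedge e_{-2}\wedge e_0\neq0 .
\end{equation}
The last inequality holds because $\gamma-z\beta\equiv-\frac12\pmod\p$.

By Kostant's theorem \cite[Theorem 1.2]{Kos78}, the nilpotent elements of $Y_0+\Lie(B)(F_v)$ form a single $U(F_v)$-orbit. Write $X_1=\Ad(u_1')Y_0$ and $X_{-1}=\Ad(u_2')Y_0$. For $t\in F_v^\times$, the linear map $X\mapsto t\Ad(\rho(t))X$ fixes $Y_0$ and scales $H$. It preserves the square class of $(x,x)$ and the non-vanishing of $x\wedge R$. It also replaces $u_i'$ by $u_i=\rho(t)u_i'\rho(t)^{-1}$, which lies in $U(\OO)$ when $t$ is small. This gives (i). Statement (ii) follows from \eqref{eqn-xx}, \eqref{eqn-w} and \eqref{eqn-semi-invariants}.
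\end{proof}

\section{The Rankin Convolution on $G$}\label{sec-rankin}
From now on $\Pi_1$ and $\Pi_2$ are as in Theorem~\ref{thm-bessel}. We realize them on spaces of smooth cusp forms, so that they are stable under all of $G(\A)$. Such forms are rapidly decreasing on $[G]$.

\subsection{Fourier Coefficients and Bessel Periods}
For a cusp form $\varphi$ and $T\in V_0(F)$, put
$$\varphi_T(g)=\int_{[N]}\varphi(ng)\psi_T^{-1}(n)\,dn,\qquad W_\varphi(g)=\int_{[U]}\varphi(ug)\psi_U^{-1}(u)\,du .$$
Then $\varphi_0=0$, and $\varphi_{m*T}(mg)=\varphi_T(g)$ for $m\in M(F)$. Since $G$ is adjoint, all generic characters of $[U]$ are rationally conjugate. So the genericity of $\Pi_i$ means that $\varphi\mapsto W_\varphi$ is non-zero on $\Pi_i$.

Suppose $(T,T)$ is not a square in $F$, and put $K=F(\sqrt{(T,T)})$. The orthogonal complement of $T$ in $V_0$ is a binary space with discriminant field $K$. Its special orthogonal group $C_T\leq\SO(V_0)$ is therefore isomorphic to the anisotropic torus $K^\times/F^\times$. The group $C_T$ has index two in the stabilizer of $T$ in $M$, and the other coset acts on $C_T$ by inversion. Hence the next definition does not depend on the choice of isomorphism.

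\begin{definition}\label{defn-bessel}
For a character $\chi$ of $[C_T]\simeq\A_K^\times/K^\times\A^\times$, the Bessel period of $\varphi$ is
$$\mathcal B_{T,\chi}(\varphi;g)=\int_{[C_T]}\varphi_T(hg)\chi^{-1}(h)\,dh .$$
A cuspidal representation has a \emph{$(K,\chi)$-Bessel model} if $\mathcal B_{T,\chi}$ does not vanish on it for some $T$ with $F(\sqrt{(T,T)})\simeq K$.
\end{definition}

\subsection{Siegel Eisenstein Series}
Let $\omega$ be a unitary character of $\A^\times/F^\times$, and put $\eta_s(p)=\omega(\nu(p))|\nu(p)|^{s+3/2}$. Write $I(\omega,s)$ for the space of $\K$-finite functions on $G(\A)$ with $f(pg)=\eta_s(p)f(g)$ for $p\in P(\A)$. A family $f_s\in I(\omega,s)$ is \emph{flat} if its restriction to $\K$ does not depend on $s$.

We need the following facts from Langlands' theory \cite[II.1.5 and IV.1]{MW95}. For a flat section $f_s$, the series
$$E(g,f_s)=\sum_{\gamma\in P(F)\backslash G(F)}f_s(\gamma g)$$
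converges absolutely for $\mathrm{Re}(s)>3/2$. It continues meromorphically to a family of automorphic forms, and
\begin{equation}\label{eqn-FE}
E(g,f_s)=E(g,\mathcal M(s)f_s).
\end{equation}
Here $\mathcal M(s)\colon I(\omega,s)\to I(\omega^{-1},-s)$ is the standard intertwining operator. It is meromorphic in $s$ and commutes with right translation by $\K$.

For $\varphi_i\in\Pi_i$, define
$$Z(\varphi_1,\varphi_2,f_s)=\int_{[G]}\varphi_1(g)\overline{\varphi_2(g)}E(g,f_s)\,dg .$$
This is a meromorphic function of $s$. For $\mathrm{Re}(s)>3/2$, unfolding the Eisenstein series and applying Parseval's identity on $[N]$ gives
\begin{equation}\label{eqn-unfold}
Z(\varphi_1,\varphi_2,f_s)=\int_{\K}\int_{[M]}\sum_{T\neq0}\varphi_{1,T}(mk)\overline{\varphi_{2,T}(mk)}\,(\eta_s\delta^{-1})(m)f_s(k)\,dm\,dk .
\end{equation}
The sum and the integrals converge absolutely, because
$$2\sum_T|\varphi_{1,T}(g)\varphi_{2,T}(g)|\leq\int_{[N]}\left(|\varphi_1(ng)|^2+|\varphi_2(ng)|^2\right)dn .$$
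We may therefore split \eqref{eqn-unfold} according to the $M(F)$-orbit of $T$.

\subsection{Unfolding $Z$: The Case of Non-Square $(T,T)$}
\begin{lemma}\label{lemma-anisotropic}
Suppose $(T,T)$ is not a square in $F$, and that the orbit of $T$ makes a non-zero contribution to \eqref{eqn-unfold}. Then there are $g\in G(\A)$ and a character $\chi$ of $[C_T]$ with
$$f_s(g)\,\mathcal B_{T,\chi}(\varphi_1;g)\,\mathcal B_{T,\chi}(\varphi_2;g)\neq0 .$$
\end{lemma}
\begin{proof}
The function $f_s$ is left invariant under $C_T(\A)$. So the contribution is a positive multiple of
$$\int_{C_T(\A)N(\A)\backslash G(\A)}f_s(g)\int_{[C_T]}\varphi_{1,T}(hg)\overline{\varphi_{2,T}(hg)}\,dh\,dg .$$
Since $[C_T]$ is compact, the inner integral equals $\sum_\chi\mathcal B_{T,\chi}(\varphi_1;g)\overline{\mathcal B_{T,\chi}(\varphi_2;g)}$.
\end{proof}

\subsection{Unfolding $Z$: The Case of Isotropic $T$}
Let $Z_{\mathrm{iso}}(\varphi_1,\varphi_2,f_s)$ be the part of \eqref{eqn-unfold} in which $(T,T)=0$.

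\begin{lemma}\label{lemma-isotropic}
For $\mathrm{Re}(s)>3/2$,
$$Z_{\mathrm{iso}}(\varphi_1,\varphi_2,f_s)=\int_{U(\A)\backslash G(\A)}W_{\varphi_1}(g)\overline{W_{\varphi_2}(g)}f_s(g)\,dg,$$
and this integral converges absolutely.
\end{lemma}
\begin{proof}
The isotropic vectors form the orbit of $e_2$, so $Z_{\mathrm{iso}}$ is the integral of $\varphi_{1,e_2}\overline{\varphi_{2,e_2}}f_s$ over $D(F)U_M(F)N(\A)\backslash G(\A)$. Expand $\varphi_{i,e_2}$ in characters of $[U_M]$. The constant term involves the integral of $\varphi_i$ over the unipotent radical of the stabilizer of $Fe_1+Fe_2$, so it vanishes by cuspidality. The non-trivial characters are permuted simply transitively by $D(F)$. Hence
$$\int_{[U_M]}\varphi_{1,e_2}(ug)\overline{\varphi_{2,e_2}(ug)}\,du=\sum_{t\in F^\times}W_{\varphi_1}(d(t)g)\overline{W_{\varphi_2}(d(t)g)} .$$
Collapsing the sum gives the formula. The same calculation for the triples $(\varphi_i,\varphi_i,|f_s|)$ has non-negative integrands, and it gives the absolute convergence.
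\end{proof}

For a place $v$, and functions $W_i$ in the $\psi_U$-Whittaker model of $\Pi_{i,v}$, define
\begin{align*}
\Lambda_v(W_1,W_2)&=\int_{U_M(F_v)\backslash M(F_v)}W_1(m)\overline{W_2(m)}(\eta_s\delta^{-1})(m)\,dm,\\
Z_v(W_1,W_2,f_v)&=\int_{\K_v}\Lambda_v(k\cdot W_1,k\cdot W_2)f_v(k)\,dk .
\end{align*}
Suppose $\varphi_1$, $\varphi_2$ and $f_s$ are non-zero pure tensors. By uniqueness of Whittaker models and Lemma~\ref{lemma-isotropic},
\begin{equation}\label{eqn-euler}
Z_{\mathrm{iso}}(\varphi_1,\varphi_2,f_s)=\prod_vZ_v(W_{1,v},W_{2,v},f_v).
\end{equation}
At almost all $v$, the integral of the absolute value of the local integrand is $1+\epsilon_v$, where the term $1$ comes from $U(F_v)\K_v$. Thus $|Z_v-1|\leq\epsilon_v$, and absolute convergence gives $\sum_v\epsilon_v<\infty$. Consequently only finitely many factors in \eqref{eqn-euler} can vanish, and the product is non-zero if none of them does.

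\section{Isolating the Isotropic Term}\label{sec-isolate}
In this section we show that if $Z$ vanishes for all choices of data outside a finite set of finite places, then one of the local integrals at those places must vanish.

\subsection{Non-Vanishing of the Local Integrals}
At a finite place, $\Lambda_v$ converges absolutely for $\mathrm{Re}(s)>3/2$, by Lemma~\ref{lemma-isotropic}. At an archimedean place, moderate growth and differentiation along the simple root vectors give the usual estimate
$$|W_i(ak)|\ll_{W_i,J}\prod_{j=1,2}|\alpha_j(a)|^{-C}(1+|\alpha_j(a)|)^{-J}\qquad\text{for every }J>0.$$
Here $a$ is diagonal, $k\in\K_v$, and $C$ depends only on $\Pi_{i,v}$. Since $\nu=\alpha_1\alpha_2$, we can fix $s_0\geq3/2$ so that, for $\mathrm{Re}(s)>s_0$, the archimedean integrals $\Lambda_v$ and \eqref{eqn-fibre} below converge absolutely, and locally uniformly under right translation of the $W_i$.

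\begin{lemma}\label{lemma-local-nonzero}
Let $v$ be any place and $\mathrm{Re}(s)>s_0$. Then neither $\Lambda_v$ nor $Z_v$ is identically zero.
\end{lemma}
\begin{proof}
Suppose $\Lambda_v=0$. Given $W_1$ and $W_2$, consider the finite measure $W_1\overline{W_2}\,\eta_s\delta^{-1}dm$ on $U_M(F_v)\backslash M(F_v)$. Let $\mu$ be its push-forward to $V_0(F_v)$ under $m\mapsto m^{-1}*e_2$. Replacing $W_1$ by $n(x)\cdot W_1$ multiplies $W_1(m)$ by $\psi((m^{-1}*e_2,x))$. So the Fourier transform of $\mu$ vanishes, and $\mu=0$.

The fibres of our map are the orbits of $D(F_v)$. Therefore
\begin{equation}\label{eqn-fibre}
\int_{F_v^\times}W_1(d(t)m)\overline{W_2(d(t)m)}\,\omega(t)|t|^{s-5/2}\,d^\times t=0
\end{equation}
for almost all $m$. The left side is continuous in $m$, so \eqref{eqn-fibre} holds at $m=1$, for all $W_1$ and $W_2$. Replacing $W_1$ by $u(r)\cdot W_1$ multiplies the integrand by $\psi(tr)$. A second use of Fourier uniqueness gives $W_1(1)\overline{W_2(1)}=0$ for all $W_1,W_2$, which is false.

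Now choose $W_1,W_2$ with $\Lambda_v(W_1,W_2)\neq0$. The function $k\mapsto\Lambda_v(k\cdot W_1,k\cdot W_2)$ is continuous and non-zero, and it transforms on the left under $P(F_v)\cap\K_v$ by $\eta_s^{-1}$. So it pairs non-trivially with some $\K_v$-finite section $f_v$.
\end{proof}

\subsection{Localizing at the Isotropic Cone}
\begin{proposition}\label{prop-isolate}
Let $S$ be a finite set of finite places, and fix $s$ with $\mathrm{Re}(s)>s_0$. For $v\in S$, fix local data with $Z_v(W_{1,v},W_{2,v},f_v)\neq0$. Then there are pure tensors $\varphi_1$, $\varphi_2$, $f_s$, having these components at the places of $S$, such that $Z(\varphi_1,\varphi_2,f_s)\neq0$.
\end{proposition}
\begin{proof}
Fix a finite place $q\notin S$. By Lemma~\ref{lemma-local-nonzero} and the discussion following \eqref{eqn-euler}, we can complete the given data to pure tensors $\varphi_1$, $\varphi_2$ and $f^q=\bigotimes_{v\neq q}f_v$ so that
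\begin{equation}\label{eqn-seed}
\Lambda_q(W_{1,q},W_{2,q})\prod_{v\neq q}Z_v(W_{1,v},W_{2,v},f_v)\neq0 .
\end{equation}
Put $\K^q=\prod_{v\neq q}\K_v$. For $\varphi\in\Pi_1$, define
\begin{equation}\label{eqn-Zprime}
Z'(\varphi)=\int_{\K^q}\int_{[M]}\sum_{T\neq0}\varphi_{T}(mk)\overline{\varphi_{2,T}(mk)}\,(\eta_s\delta^{-1})(m)f^q(k)\,dm\,dk .
\end{equation}
Let $\K'\leq\K_q$ be an open subgroup which fixes $\varphi$ and $\varphi_2$, and is small enough that $\eta_s$ is trivial on $P(F_q)\cap\K'$. Let $f_q$ be the section supported on $P(F_q)\K'$ and equal on $\K'$ to the constant $\mathrm{vol}(\K_q\cap P(F_q)\K')^{-1}$. By \eqref{eqn-unfold},
$$Z'(\varphi)=Z(\varphi,\varphi_2,f^q\otimes f_q).$$
In particular, \eqref{eqn-Zprime} converges absolutely. Moreover, by \eqref{eqn-euler}, the isotropic part of $Z'(\varphi_1)$ is the number \eqref{eqn-seed}. It suffices to find a pure tensor $\varphi$, differing from $\varphi_1$ only at $q$, with $Z'(\varphi)\neq0$.

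Since $\varphi_1$ is fixed by a lattice in $N(F_q)$, there is a lattice $L\subset V_0(F_q)$ such that $\varphi_{1,T}(mk)=0$ unless $m_q^{-1}*T\in L$. Here and below $k\in\K^q$. For $j\geq1$, let $h_j$ be the characteristic function of the compact open set
$$\{T'\in L\colon |(T',T')|_q\leq1/j\}.$$
Write $h_j(T')=\int\widehat h_j(x)\psi((T',x))\,dx$, with $\widehat h_j$ a Schwartz--Bruhat function on $V_0(F_q)$, and put
$$\varphi^{(j)}=\int_{V_0(F_q)}\widehat h_j(x)\,n(x)\cdot\varphi_1\,dx .$$
Then
$$\varphi^{(j)}_T(mk)=h_j(m_q^{-1}*T)\,\varphi_{1,T}(mk).$$
If $(T,T)=0$, the right side equals $\varphi_{1,T}(mk)$ for every $j$. If $(T,T)\neq0$, it is zero once $j$ is large in terms of $m$ and $T$. Since $0\leq h_j\leq1$, dominated convergence shows that $Z'(\varphi^{(j)})$ tends to \eqref{eqn-seed}. So $Z'(\varphi^{(j)})\neq0$ for large $j$.
\end{proof}

\section{The Existence of a Common Bessel Model}\label{sec-test}
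Until Subsection~\ref{subsec-proof}, we fix an odd place $v$ of residue characteristic $p$, an element $\Delta\in F_v^\times$, and elements $u_i$, $Y_i$, $c$ as in Lemma~\ref{lemma-pair}.

\subsection{Characters of Congruence Subgroups}
For $\ell\geq1$, let $\K(\ell)$ be the kernel of $G(\OO)\to G(\OO/\p^\ell)$. Choose $\tau=\tau_\ell\in F_v^\times$ so that $r\mapsto\psi(\tau r)$ is trivial on $\p^{2\ell}$ but not on $\p^{2\ell-1}$. For $Y\in\g(\OO)$, the formula
$$\theta_Y(k)=\psi(\tau\langle Y,k-1\rangle)$$
defines a character of $\K(\ell)$. It satisfies $\theta_Y(k_0^{-1}kk_0)=\theta_{\Ad(k_0)Y}(k)$ for $k_0\in G(\OO)$.

For $X\in\p^\ell\g(\OO)$, the Cayley transform $\cay(X)=(1+X/2)(1-X/2)^{-1}$ lies in $\K(\ell)$, and
\begin{equation}\label{eqn-cayley}
\theta_Y(\cay(X))=\psi(\tau\langle Y,X\rangle).
\end{equation}
The element $\cay(X)$ preserves the subspaces preserved by $X$ and fixes the vectors killed by $X$. It is unipotent if $X$ is nilpotent, and $\cay(e_1\wedge x)=n(x)$.

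We impose on $\omega$ the condition
\begin{equation}\label{eqn-omega}
\omega_v(1+r)=\psi(-\tau cr)\qquad(r\in\p^\ell).
\end{equation}
If $b\in P(F_v)\cap\K(\ell)$, then $\langle H,b-1\rangle=-\frac12(\nu(b)-\nu(b)^{-1})\equiv1-\nu(b)$ modulo $\p^{2\ell}$. So \eqref{eqn-omega} says that
\begin{equation}\label{eqn-omega2}
\omega_v\circ\nu=\theta_{cH}\quad\text{on }P(F_v)\cap\K(\ell).
\end{equation}
We say that a function $\phi$ on $G(F_v)$ or $G(\A)$ has \emph{type $Y$ at $v$} if $\phi(gk)=\theta_Y(k)\phi(g)$ for all $k\in\K(\ell)$.

\subsection{Test Vectors for the Isotropic Term}
\begin{lemma}\label{lemma-howe}
If $\ell$ is large enough, then for $i=1,2$ the Whittaker model of $\Pi_{i,v}$ contains a function $W_i$ of type $Y_i$ with $W_i(\rho(\tau))\neq0$. Its restriction to $M(F_v)$ is supported on $U_M(F_v)\rho(\tau)(M(F_v)\cap\K(\ell))$.
\end{lemma}
\begin{proof}
In this proof we write groups for their $F_v$-points, and we put $t=\rho(\tau)$.

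The first assertion is the construction of Howe vectors. Fix $W^0$ in the Whittaker model with $W^0(1)=1$. For large $\ell$, the group $t(\overline B\cap\K(\ell))t^{-1}$ is contained in $\K(\ell)$ and fixes $W^0$. Put
$$W(g)=\frac1{\mathrm{vol}(\K(\ell))}\int_{\K(\ell)}\theta_{Y_0}^{-1}(k)\,W^0(gkt^{-1})\,dk,$$
which has type $Y_0$. We have $\K(\ell)=(U\cap\K(\ell))(\overline B\cap\K(\ell))$. The character $\theta_{Y_0}$ is trivial on the second factor, and on the first it equals $u\mapsto\psi_U(tut^{-1})$. Hence $W(t)=1$. The function $W_i(g)=W(gu_i)$ then has type $Y_i$, and $W_i(t)=\psi_U(tu_it^{-1})\neq0$.

For the second assertion, suppose $W_i(tm)\neq0$ with $m\in M$. Write $m=uak$, with $u\in U_M$, $a$ diagonal and $k\in M(\OO)$. Then $W_i(tak)\neq0$. For $X\in\p^\ell\Lie(U)(\OO)$, evaluate $W_i(ta\cay(X)k)$ first by left equivariance and then by right equivariance. Comparing the two results gives
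\begin{equation}\label{eqn-support}
\langle\Ad(a^{-1})Y_0-\Ad(k)Y_i,\ \Lie(U)(\OO)\rangle\subseteq\p^\ell .
\end{equation}
Since $Y_i-Y_0\in\Lie(B)$, the elements $Y_i$ and $Y_0$ define the same functional on $\Lie(U)$. Restricting \eqref{eqn-support} to $\n$, we obtain
$$\alpha_1(a)e_2\equiv k*e_2\pmod{\p^\ell}.$$
So $k$ stabilizes the line spanned by $e_2$ modulo $\p^\ell$. The stabilizer of this line in $M$ is the smooth $\OO$-group $B\cap M$, and hence $k\in(B\cap M)(\OO)\cdot(M\cap\K(\ell))$.

After changing $u$ and $a$, we may thus assume $k\in M\cap\K(\ell)$. Now \eqref{eqn-support} reads $\alpha_1(a)\equiv\alpha_2(a)\equiv1\pmod{\p^\ell}$, which means that $a\in\K(\ell)$. Since $t$ normalizes $U_M$, the lemma follows.
\end{proof}

\begin{proposition}\label{prop-seed}
Let $W_1,W_2$ be as in Lemma~\ref{lemma-howe}, and assume \eqref{eqn-omega}. There is a flat local section $f_v$ of type $cH$ such that $Z_v(W_1,W_2,f_v)\neq0$ for all $s$.
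\end{proposition}
\begin{proof}
Let $f_v$ be supported on $P(F_v)\K(\ell)$, with $f_v(bk)=\eta_s(b)\theta_{cH}(k)$. This is well defined by \eqref{eqn-omega2}. Since $Y_1-Y_2+cH=0$, the product $W_1\overline{W_2}f_v$ is right invariant under $\K(\ell)$. So $Z_v(W_1,W_2,f_v)$ is a positive multiple of $\Lambda_v(W_1,W_2)$, and the integrand of $\Lambda_v(W_1,W_2)$ is right invariant under $M(F_v)\cap\K(\ell)$. By Lemma~\ref{lemma-howe}, that integral is a positive multiple of
$$W_1(\rho(\tau))\overline{W_2(\rho(\tau))}\,(\eta_s\delta^{-1})(\rho(\tau)),$$
which is non-zero.
\end{proof}

\subsection{The Other Side of the Functional Equation}
The operator $\mathcal M(s)$ preserves the type of a section but inverts $\omega$. The next result shows that these two facts already determine which $T$ can contribute after the functional equation is applied.

\begin{proposition}\label{prop-dual}
The following holds for all large $\ell$. Assume \eqref{eqn-omega}. Let $f^*\in I(\omega^{-1},s)$ have type $cH$ at $v$, and let $\varphi$ be a cusp form of type $Y_1$ at $v$. Suppose $T\in V_0(F)$ and $g\in G(\A)$ satisfy $f^*(g)\varphi_T(g)\neq0$. Then
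\begin{enumerate}[(i)]
\item $(T,T)\in\Delta F_v^{\times2}$, and
\item if $(T,T)$ is not a square in $F$ and $\mathcal B_{T,\chi}(\varphi;g)\neq0$, then $\chi$ is wildly ramified at $v$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\Omega_\ell$ be the set of pairs $(k,T')\in G(\OO)\times V_0(\OO)$ such that
\begin{equation}\label{eqn-Omega}
c(\Ad(k)H+H)\in\n(\OO)+\p^\ell\g(\OO),\qquad T'\equiv y(\Ad(k)Y_1)\pmod{\p^\ell}.
\end{equation}
These compact sets decrease with $\ell$. By \eqref{eqn-Pw}, their intersection consists of the pairs $(k,y(\Ad(k)Y_1))$ with $k\in G(\OO)\cap P(F_v)w$. Lemma~\ref{lemma-pair}(ii) shows that this intersection lies in the open set defined by
$$(T',T')\in\Delta F_v^{\times2},\qquad T'\wedge R(\Ad(k)Y_1)\neq0 .$$
By compactness some $\Omega_{\ell_0}$ lies in the same open set, and the valuation of $T'\wedge R(\Ad(k)Y_1)$ is bounded on $\Omega_{\ell_0}$. So for all large $\ell$, every $(k,T')\in\Omega_\ell$ satisfies
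\begin{equation}\label{eqn-Omega2}
(T',T')\in\Delta F_v^{\times2},\qquad T'\wedge R(\Ad(k)Y_1)\not\equiv0\pmod{\p^\ell}.
\end{equation}

Fix such an $\ell$. Multiplying $g$ on the left by an element of $N(F_v)$ affects neither the hypotheses nor the conclusions. We may therefore assume $g_v=mk$, with $m\in M(F_v)$ and $k\in G(\OO)$. Put $T'=\tau^{-1}(m^{-1}*T)$. We claim that $(k,T')\in\Omega_\ell$.

Replace $g_v$ by $mbk$, where $b\in P(F_v)\cap\K(\ell)$. By left equivariance and \eqref{eqn-omega2}, this multiplies $f^*(g)$ by $\theta_{-cH}(b)$. By right equivariance, it multiplies $f^*(g)$ by $\theta_{c\Ad(k)H}(b)$. Since $f^*(g)\neq0$, the two characters agree. The annihilator of $\Lie(P)$ is $\n$, so \eqref{eqn-cayley} gives the first condition in \eqref{eqn-Omega}.

Apply the same argument to $\varphi_T(g)$, with $b=n(x)$ and $x\in\p^\ell V_0(\OO)$. It gives
$$\psi((m^{-1}*T,x))=\psi(\tau(y(\Ad(k)Y_1),x)),$$
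which is the second condition in \eqref{eqn-Omega}. This proves the claim. Since $(T,T)$ and $(T',T')$ differ by a non-zero square factor, (i) follows from \eqref{eqn-Omega2}.

For (ii), define $X\in\wedge^2V_0(\OO)$ by requiring that
$$T'\wedge R=\langle R,X\rangle\,e_2\wedge e_0\wedge e_{-2}\qquad\text{for all }R\in\wedge^2V_0(F_v).$$
Taking $R=T'\wedge z$ gives $(T',Xz)=0$ for all $z\in V_0(F_v)$, and hence $XT'=0$. So the elements
$$h_r=m\cay(rX)m^{-1}\qquad(r\in\p^\ell)$$
lie in the pro-$p$ group $C_T(F_v)\cap m\K(\ell)m^{-1}$. Since $\varphi$ has type $Y_1$, we have
$$\varphi_T(hh_rg)=\psi\bigl(\tau r\langle R(\Ad(k)Y_1),X\rangle\bigr)\,\varphi_T(hg)\qquad(h\in C_T(\A)).$$
If $\mathcal B_{T,\chi}(\varphi;g)\neq0$, then $\chi(h_r)$ must equal the scalar on the right. By \eqref{eqn-Omega2}, this scalar differs from $1$ for some $r\in\p^\ell$.
\end{proof}

\subsection{The Global Argument}\label{subsec-proof}
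\begin{proof}[Proof of Theorem~\ref{thm-bessel}]
Enlarging $S$, we may assume that one of the algebras $K_v$ is a field. It is enough to produce a single pair $(K,\chi)$. Indeed, any finite list of quadratic fields can be excluded by adding further places to $S$ and prescribing different completions there.

For $v\in S$, write $K_v=F_v[x]/(x^2-\Delta_v)$, and apply Lemma~\ref{lemma-pair} to $\Delta_v$ to obtain $Y_{1,v}$, $Y_{2,v}$ and $c_v$. Choose $\ell_v$ large enough for Lemma~\ref{lemma-howe} and Proposition~\ref{prop-dual}. The compact group $\prod_{v\in S}(1+\p_v^{\ell_v})$ embeds in $\A^\times/F^\times$. So there is a unitary Hecke character $\omega$ satisfying \eqref{eqn-omega} at every $v\in S$.

At the places of $S$, take the data of Proposition~\ref{prop-seed}. By Proposition~\ref{prop-isolate}, they extend to cusp forms $\varphi_i\in\Pi_i$ and a flat section $f_s\in I(\omega,s)$ such that the meromorphic function $Z(\varphi_1,\varphi_2,f_s)$ is not identically zero.

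As $s$ varies, the restrictions of $\mathcal M(s)f_s$ to $\K$ lie in a fixed finite-dimensional space, and they have type $c_vH$ at each $v\in S$. Hence
$$\mathcal M(s)f_s=\sum_ja_j(s)f^{(j)}_{-s},$$
where the sum is finite, the $a_j$ are meromorphic, and each $f^{(j)}_s\in I(\omega^{-1},s)$ is a flat section of type $c_vH$ at every $v\in S$. By \eqref{eqn-FE},
$$Z(\varphi_1,\varphi_2,f_s)=\sum_ja_j(s)Z(\varphi_1,\varphi_2,f^{(j)}_{-s}).$$
So one of the meromorphic functions $Z(\varphi_1,\varphi_2,f^{(j)}_s)$ is not identically zero. Choose a point $s$ with $\mathrm{Re}(s)>3/2$ at which it does not vanish, and put $f^*=f^{(j)}_s$.

Now apply \eqref{eqn-unfold} to $f^*$, with $\omega^{-1}$ in place of $\omega$. The orbit of some vector $T$ makes a non-zero contribution. By Proposition~\ref{prop-dual}(i), $(T,T)\in\Delta_vF_v^{\times2}$ for all $v\in S$. Since some $K_v$ is a field, $K=F(\sqrt{(T,T)})$ is a quadratic field, and it has the required completions.

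Lemma~\ref{lemma-anisotropic} provides $g$ and $\chi$ with
$$f^*(g)\,\mathcal B_{T,\chi}(\varphi_1;g)\,\mathcal B_{T,\chi}(\varphi_2;g)\neq0 .$$
Thus $\Pi_1$ and $\Pi_2$ both have a $(K,\chi)$-Bessel model. Finally, multiplying $g$ on the left by a suitable element of $C_T(\A)$, we may also assume $\varphi_{1,T}(g)\neq0$. Proposition~\ref{prop-dual}(ii) then shows that $\chi$ is wildly ramified at every $v\in S$.
\end{proof}

\section{An Application to Central $L$-Values}\label{sec-application}
To pass from Bessel periods to central values, we use three known results. Let $\pi$ and $\pi'$ be non-isomorphic cuspidal representations of $\PGL_2(\A)$. View $\pi\boxtimes\pi'$ as a representation of the split group $\mathrm{GSO}_4(\A)$, and let $\Theta(\pi,\pi')$ be its global theta lift to $\mathrm{GSp}_4(\A)$. The lift has trivial central character, so it is a space of automorphic forms on $G$.

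\begin{theorem}\label{thm-known}
Let $K/F$ be a quadratic field, embedded in the algebra of $2\times2$ matrices over $F$, and let $\chi$ be a character of $\A_K^\times/K^\times\A^\times$.
\begin{enumerate}[(i)]
\item \textup{(Howe--Piatetski-Shapiro \cite{HPS83})} The space $\Theta(\pi,\pi')$ is cuspidal and globally generic.
\item \textup{(Prasad--Takloo-Bighash \cite{PTB11})} If $\Theta(\pi,\pi')$ has a $(K,\chi)$-Bessel model, then the toric period
$$\phi\mapsto\int_{K^\times\A^\times\backslash\A_K^\times}\phi(h)\chi^{-1}(h)\,dh$$
is non-zero on both $\pi$ and $\pi'$.
\item \textup{(Waldspurger \cite{Wal85})} If this period is non-zero on $\pi$, then $L(1/2,\pi\times\sigma_\chi)\neq0$.
\end{enumerate}
\end{theorem}
The choice between $\chi$ and $\chi^{-1}$ in these statements is immaterial, since the two characters are conjugate under $\mathrm{Gal}(K/F)$.

\begin{proof}[Proof of Theorem~\ref{thm-four}]
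If a representation is repeated in the list $\pi_1,\dots,\pi_4$, replace the repetitions by other cuspidal representations. We may thus assume that the $\pi_i$ are pairwise non-isomorphic. We may also assume that $S$ is non-empty.

By Theorem~\ref{thm-known}(i), the spaces $\Theta(\pi_1,\pi_2)$ and $\Theta(\pi_3,\pi_4)$ have irreducible, globally generic, cuspidal summands $\Pi_1$ and $\Pi_2$. Theorem~\ref{thm-bessel} gives infinitely many fields $K$, each with a character $\chi$ satisfying condition (i) of Theorem~\ref{thm-four}, such that $\Pi_1$ and $\Pi_2$ both have a $(K,\chi)$-Bessel model. Since $\chi$ is wildly ramified at an odd place, $\chi^2\neq1$ and $\sigma_\chi$ is cuspidal. Parts (ii) and (iii) of Theorem~\ref{thm-known} give $L(1/2,\pi_i\times\sigma_\chi)\neq0$ for $i=1,2,3,4$.
\end{proof}

\end{document}
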